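# Spin monodromy, exterior powers and prescribed Veech groups for square-tiled surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. An *origami* is a connected finite translation cover of $\mathbb T$ branched over torsion points, up to a linear change of coordinates. Flat subbundles of the Hodge bundle over the $SL_2(\mathbb R)$-orbit of an origami $Y$ correspond to $\mathrm{Aff}(Y)$-invariant subspaces of $H_1(Y)$.

Matheus and Weitze-Schmithüsen constructed isotropic invariant subbundles by realizing certain finite covers of orbits as orbits. Two questions lie behind their note. Which flat bundles occur in the Hodge bundle? Which finite covers of an orbit are again orbits?

**Monodromy.** Filip (*Zero Lyapunov exponents and monodromy of the Kontsevich–Zorich cocycle*, Duke 2017) proved that, up to compact factors and finite index, the monodromy of an irreducible flat subbundle belongs to the following list:

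* $\mathfrak{sp}(2g,\mathbb R)$, $\mathfrak{su}(p,q)$ or $\mathfrak{so}^*(2d)$ in the standard representation;
* $\mathfrak{su}(p,1)$ in an exterior power;
* $\mathfrak{so}(n,2)$ in a spin or half-spin representation.

He asked which entries occur. Standard representations do, by work of Avila–Matheus–Yoccoz, Filip–Forni–Matheus, Gutiérrez-Romo and others. To my knowledge, no entry of the last two lines has been realized, except through low-dimensional isomorphisms with the first line.

**Theorem A.** *Let $(\mathfrak g,V)$ be one of:*

1. *$\mathfrak{su}(p,1)$ acting on $\Lambda^k\mathbb C^{p+1}$, with $3\le p\le5$ and $1\le k\le p$;*
2. *$\mathfrak{so}(n,2)$ in the spin representation ($n$ odd) or a half-spin representation ($n$ even), with $3\le n\le10$.*

*There are an origami $Y$ and an $\mathrm{Aff}(Y)$-invariant subspace of $H_1(Y,\mathbb C)$ on which the real Zariski closure of $\mathrm{Aff}(Y)$ has Lie algebra $\mathfrak g$, acting as on $V$.*

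Thus no family can be removed from Filip's list. The new cases are $(p,k)=(4,2),(5,2),(5,3)$, up to duality, and $n=5,7,8,9,10$. The case $(5,3)$ is of real type. It gives an absolutely irreducible real subbundle of rank 20 with eight zero Lyapunov exponents, which no complex or quaternionic structure explains.

**Veech groups.** Schmithüsen realized many congruence subgroups as Veech groups. Ellenberg and McReynolds (*Arithmetic Veech sublattices of $SL(2,\mathbb Z)$*, Duke 2012) realized all finite-index subgroups of $\Gamma(2)$ containing $-I$. We remove both restrictions and prescribe the affine group itself.

**Theorem B.** *Every finite-index subgroup of $SL_2(\mathbb Z)$ is the Veech group of an origami without nontrivial translations. Moreover, if $X$ is an origami of genus at least 2 and $\Gamma\le\mathrm{Aff}(X)$ has finite index, there is a cover of origamis $Y\to X$ for which descent defines an isomorphism $\mathrm{Aff}(Y)\cong\Gamma$.*

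Together with the Gutkin–Judge theorem, this classifies arithmetic Veech lattices: they are exactly the conjugates of finite-index subgroups of $SL_2(\mathbb Z)$.

**Theorem C.** *Given also a real representation $\rho$ of $\Gamma$ with finite image, $Y$ can be chosen so that $H_1(Y,\mathbb R)$ contains an invariant isotropic subspace isomorphic to $\rho$.*

I do not settle Filip's question for $p\ge6$ or $n\ge11$. References and statements of priority are from memory.

The proof of Theorem A borrows from Boalch's group-valued Stokes data and Katz's convolution on $\mathbb G_m$. The use of point-pushing goes back to Diaz–Donagi–Harbater, Asada and Ellenberg–McReynolds. Marking points by ramification follows Schmithüsen.

## 2. Picard–Lefschetz theory on a cylinder

### Systems

Fix $\zeta\in\mathbb C$ with $|\zeta|=1$. A *system of type $\zeta$* consists of:

* points $p_1,\dots,p_m\in\mathbb C$ whose real parts $x_i$ are distinct modulo $\mathbb Z$;
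* a vector space $F$ with a nondegenerate sesquilinear form, antilinear in the first variable, such that $\langle w,v\rangle=-\zeta\overline{\langle v,w\rangle}$;
* nonzero vectors $v_i\in F$ with $\langle v_i,v_i\rangle=1-\zeta$.

The maps $r_i(v)=v-\langle v_i,v\rangle v_i$ are isometries. Define a local system on $\mathbb C\setminus\bigcup(p_i+\mathbb Z)$ that is trivial off the downward vertical rays from the punctures, and for which crossing the ray below $p_i+k$ from right to left applies $r_i$.

For $q\ne0,1$, descend it to a local system $M_q$ on the punctured cylinder, twisted so that translating a chain by $1$ multiplies it by $q^{-1}$. Let $H_q$ be $H_1(M_q)$ modulo classes supported on small circles around the $p_i$.

Since $M_q$ is acyclic near the top end, homology can be computed relative to that end. It is a sum of $m$ copies of $F$, one for each lasso descending vertically and circling $p_i$. A lasso with coefficient $v$ has boundary $(r_i-1)v$. Hence $H_q$ has a basis of *thimbles* $e_i$, the lasso classes with boundary $v_i$.

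The same construction in the plane gives a free $\mathbb C[q^{\pm1}]$-module $\mathcal V$ that specializes to $H_q$. The thimble at $p_i+k$ is $q^{-k}e_i$, and its boundary is $\partial(q^{-k}e_i)=v_i$.

Now move the points, keeping the trivialization at the top. Suppose two neighbours exchange their horizontal order. Let $e,f$ be their thimbles, from left to right, and put $g=\langle\partial e,\partial f\rangle$. The new thimbles, from left to right, are
$$
\begin{aligned}
&(f-ge,\ e)&&\text{if the right point passes below},\\
&(f,\ e-\bar gf)&&\text{if the left point passes below}.
\end{aligned}\tag{1}
$$
Indeed, the lower point crosses the cut of the upper one, so its vector becomes $\partial f-g\,\partial e$ or $\partial e-\bar g\,\partial f$. Its thimble changes by a multiple of the upper thimble, and the boundary determines the multiple.

The *transport matrix* $P(q)$ of a path expresses the final thimbles in terms of the initial ones. It depends only on the homotopy class of the path and the initial Gram matrix $G=(\langle v_i,v_j\rangle)$.

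Define a $\mathbb C$-sesquilinear form $b$ on $\mathcal V$ by its values on thimbles: $b(e,e)=1$, $b(e,f)=\langle\partial e,\partial f\rangle$ if $e$ is left of $f$, and $b(e,f)=0$ if $e$ is right of $f$. Then
$$b(y,z)-\zeta\overline{b(z,y)}=\langle\partial y,\partial z\rangle .$$
After a move (1), $b$ is again unitriangular, so $b$ is invariant under transport. For $0<q<1$, put $B(q)_{ij}=\sum_k b(e_i,q^{-k}e_j)\,q^k$. Transport changes this matrix by
$$B(q)\longmapsto P(q^{-1})^*B(q)P(q).\tag{2}$$

If all $x_i$ lie in an interval of length less than 1, then
$$B(q)=B_0+\frac q{1-q}\,G,\qquad B_0=(b(e_i,e_j)),\qquad G=B_0-\zeta B_0^*.\tag{3}$$
Conversely, suppose $B_0$ is unitriangular for the order of such $x_i$ and no column of $G$ vanishes. Then $B_0$ defines a system with $F=\mathbb C^m/\ker G$.

### Two systems transported together

Let $E,W$ be vector spaces whose bases are each labelled by distinct rational linear forms on $\mathbb R^d$, called weights. Let $\mathbf G\subset GL(E)\times GL(W)$ be a complex algebraic group. Assume:

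* $\mathbf G$ is stable under conjugate transposition and contains $q^x=\mathrm{diag}(q^{w(x)})$ for all $q>0$ and $x\in\mathbb R^d$;
* among the differences of two distinct weights of $E$ or of two distinct weights of $W$, proportional ones agree up to sign;
* the kernel of $\mathbf G\to GL(W)$ acts on $E$ by scalars.

A *$\mathbf G$-pair* at $a\in\mathbb C^d$ consists of two systems, possibly of different types, whose points are the values $w(a)$ of the weights of $E$ and of $W$, and which satisfy
$$B(q):=(B_E(q),B_W(q))\in\mathbf G\qquad(0<q<1).$$

**Proposition 1.** *Along a path of parameters $a$ with no collisions modulo $\mathbb Z$ within either system, a $\mathbf G$-pair remains a $\mathbf G$-pair, and $(P_E(q),P_W(q))\in\mathbf G$ for all $q\ne0$.*

*Proof.* After a homotopy, it suffices to consider $x=\operatorname{Re}a$ crossing a single wall $\ell(x)+k=0$ at a generic point $x^0$. Here $\ell$ is a difference of weights, $k\in\mathbb Z$, and $\ell(x)+k>0$ before the crossing.

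By the second assumption, the pairs exchanging order are exactly the $(p_i,p_j+k)$ with $w_j-w_i=\ell$, and their translates. They are disjoint, because no three weights of one system are collinear. They all undergo the same case of (1), because $p_j+k-p_i=\ell(a)+k$.

Put $L(q)=1+\sum G_{ij}q^kE_{ij}$, summing matrix units over these pairs in both systems. By (1), $P(q)$ is either $L(q)^{-1}$ or $(L(q^{-1})^*)^{-1}$. The definition of $B$ gives
$$L(1)=\lim_{q\to0^+}q^{-x^0}B(q)\,q^{x^0},\qquad L(q)=q^{x^0}L(1)\,q^{-x^0}.$$
Thus $L(q)$ and $P(q)$ lie in $\mathbf G$ for $q>0$, and then for all $q\neq0$ by Zariski density. Formula (2) finishes the proof. ∎

## 3. Passing to origamis

Let $\nu$ be a multiple of the first basis vector of $\mathbb R^d$, such that $w(\nu)\in\mathbb Z$ for weights of $E$ and $w(\nu)\in\{0,\pm1\}$ for weights of $W$. Let $c=(0,c_2,\dots,c_d)\in\mathbb Q^d$.

Choose an even integer $N$ so divisible that $Nw(c)\in\mathbb Z$ for all weights, and that points $w(t\nu+c)$ with different velocities collide only when $t\in\frac1{2N}\mathbb Z$. Put
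$$T=(\mathbb C\setminus\tfrac1{2N}\mathbb Z)/\mathbb Z .$$
Points with equal velocity may coincide. We separate them by using $a(t)=t\nu+c'$, where $c'$ is real, generic and very close to $c$, and $t$ ranges over a compact deformation retract of $T$.

Fix a root of unity $q\neq1$. Suppose we have a $\mathbf G$-pair at $a(t_0)$ such that **the $r_i$ of the $W$-system generate a finite group**.

The vectors of the $W$-system then stay in a finite set. Hence a finite-index subgroup $\Pi\le\pi_1(T,t_0)$ returns them to themselves. Closing up a path from $t_0$ to $t_0+j$ multiplies transport by $q^{j\nu}\in\mathbf G$.

Elements of $\Pi$ preserve $B_W$, so they preserve $B_E$ up to a scalar function. Each diagonal entry of $B_E$ depends only on the type, so the scalar is 1. Transport therefore gives a homomorphism
$$(P_E,P_W):\Pi\to\mathbf G,$$
in which $P_W$ is the monodromy on the space $H_q$ of the $W$-system. We may freely replace $\Pi$ by a finite-index subgroup.

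**Proposition 2.** *Let $V$ be a quotient of the $\Pi$-module $W$, with $\dim V>2$, that is irreducible under every finite-index subgroup. After shrinking $\Pi$, there are an origami $Y$ and a homomorphism $\Pi\to\mathrm{Aff}(Y)$ with finite-index image such that $V$ embeds equivariantly in $H_1(Y,\mathbb C)$.*

*Proof.* The function $\lambda(z)=\sin^2(\pi Nz)$ is an unramified cover $T\to\Sigma:=\mathbb C\setminus\{0,1\}$. Hence
$$\mathcal U=\{(t,z)\in T^2:\lambda(z)\ne\lambda(t)\}$$
is a finite unramified cover of $\{(\lambda,x)\in\Sigma^2:x\ne\lambda\}$. Its fibre $U_t$ is the cylinder punctured at $\frac1{2N}\mathbb Z$ and at $\pm t+\frac1N\mathbb Z$. Surround these punctures by small disjoint discs. For $c'$ close to $c$, each $W$-point lies in one disc and moves rigidly with it.

Over the cover of $T$ defined by $\Pi$, the local systems $M_q$ of the $W$-system fit together into a local system on the total space, trivial along a section near the top. Its monodromy is generated by $q$ and the $r_i$, so it is finite. Restricting to the complement of the discs gives a finite local system $\mathcal M$ on the pullback of $\mathcal U$.

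The cokernel of $H_1(U_{t_0},\mathcal M)\to H_1(M_q)$ embeds in the homology of the punctured discs relative to their boundaries. The discs form product families and the local system is finite, so $\Pi$ acts on that homology through a finite group. Consequently $V$ is a quotient of $H_1(U_{t_0},\mathcal M)$.

Take a finite unramified cover of the total space that trivializes $\mathcal M$ and dominates the Legendre family $y^2=x(x-1)(x-\lambda)$ with its 2-torsion removed. The Legendre family is a flat bundle of real tori, whose linear holonomy has finite index in $SL_2(\mathbb Z)$. Lift this flat connection. After shrinking $\Pi$, it acts by affine maps on a component $Y^\circ$ of the fibre. The completion $Y$ is an origami.

The map $H_1(Y^\circ,\mathbb C)\otimes F\to H_1(U_{t_0},\mathcal M)$ is equivariant, with trivial action on $F$, and is onto by transfer. Loops around punctures of $Y^\circ$ span a module with finite monodromy. So $V$ is a composition factor of $H_1(Y,\mathbb C)$. Monodromy in a smooth projective algebraic family is semisimple (Deligne, *Théorie de Hodge II*, 4.2.6), so $V$ is a summand.

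Finally, $Y$ has genus at least 2 and the derivatives of $\Pi$ form a lattice. Thus the image of $\Pi$ has finite index in $\mathrm{Aff}(Y)$. ∎

Theorem B is proved independently in §6. Applying it to the image of $\Pi$, and transferring $V$ to the cover, makes $V$ invariant under the whole affine group. To prove Theorem A, it therefore remains to construct $\mathbf G$-pairs and compute the closure of $P_E(\Pi)$.

## 4. Exterior powers

Let $d=p+1\in\{4,5,6\}$, $E=\mathbb C^d$, $W=\Lambda^kE$ and $\mathbf G=\{(g,\Lambda^kg):g\in GL(E)\}$, with the usual weights. The three assumptions of §2 hold. Take $\nu=(1,0,\dots,0)$ and small generic parameters $0<t_0<c_2<\dots<c_d$.

Put $\zeta=e^{i\pi/3}$. Let $B_0$ be unitriangular with every entry above the diagonal equal to $1-\zeta$. Every entry of $G=B_0-\zeta B_0^*$ equals $1-\zeta$. Since $G$ has rank one,
$$\Lambda^k(B_0+sG)=C_0+sG_W,\qquad C_0=\Lambda^kB_0,$$
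for some matrix $G_W$. Setting $s=-1$ gives $G_W=C_0-\zeta^kC_0^*$. By (3), $B_0$ and $C_0$ define a $\mathbf G$-pair, of types $\zeta$ and $\zeta^k$.

**Finiteness.** Let $\iota$ be contraction with the sum of the coordinates, and let $K\subset E$ be the kernel of that sum. Cofactor expansion gives
$$G_W(y,z)=(1-\zeta)\,(\Lambda^{k-1}B_0)(\iota y,\iota z),\qquad \iota y,\iota z\in\Lambda^{k-1}K.$$
In the basis $e_i-e_{i+1}$ of $K$, the form $\zeta^{-1/2}B_0$ is Hermitian and tridiagonal. Its diagonal entries are $\sqrt3$, and the adjacent entries have modulus 1. Its least eigenvalue is therefore
$$\sqrt3-2\cos(\pi/d)\ge0 .$$
So $G_W$ is a multiple of a semidefinite Hermitian form. The $r_i$ preserve a $\mathbb Z[\zeta]$-lattice and a definite form on $W/\ker G_W$, and hence generate a finite group.

**Monodromy.** Take $q=-1$. Up to complex conjugation, the $E$-system is the rank-one Deligne–Mostow local system with weights
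$$\Big(\underbrace{\tfrac16,\dots,\tfrac16}_{d},\ \tfrac12,\ \tfrac{9-d}6\Big).$$
These weights sum to 2 and satisfy Mostow's half-integrality condition. The projective monodromy of the pure mapping class group is therefore a lattice in $PU(p,1)$ (Deligne–Mostow and Mostow, Publ. IHÉS 63, 1986), and is Zariski dense by Borel's theorem.

The subgroup pushing the first point is normal, and its image contains a complex reflection of order 3. Since $PU(p,1)$ is simple, that image is also dense. The projective image of $P_E(\Pi)$ has finite index in it. Determinants of elements of $P_E(\Pi)$ are units of $\mathbb Z[\zeta]$, hence roots of unity. So the real Zariski closure has Lie algebra $\mathfrak{su}(p,1)$. Proposition 2 proves Theorem A(1). ∎

## 5. Spin representations

### 5.1 The pair

On $U=\mathbb R^6$, let $\beta(y,z)=y^TAz$, where
$$A=\begin{pmatrix}1&1&1&1&1&2\\0&1&0&0&0&1\\0&0&1&0&0&1\\0&0&0&1&0&1\\0&0&0&0&1&1\\0&0&0&0&0&1\end{pmatrix}.$$
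This is the Euler form of the weighted projective line of type $(2,2,2,2)$. We have
$$\beta(y,y)=\sum_{i=2}^5\Big(y_i+\frac{y_1+y_6}2\Big)^2.\tag{4}$$
The matrix $\Omega=A-A^T$ has entries $\delta_j-\delta_i$, where $\delta=(0,1,1,1,1,2)$, so it has rank 2.

Let $U_2$ be the radical of (4), and let $U_4=\ker\Omega$. Since $A$ is invertible, $U=U_2\oplus U_4$. The summands are $\beta$-orthogonal on both sides. The form $\beta$ is symplectic on $U_2$ and symmetric positive definite on $U_4$. Thus some $g\in SL_6(\mathbb R)$ satisfies
$$g^TAg=\epsilon\oplus I_4,\qquad\epsilon=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\tag{5}$$

Let $E=(U^*\oplus U)_{\mathbb C}$, with quadratic form $Q(\xi,y)=\xi(y)$ and basis $e_i^*,e_i$ of weights $-a_i,a_i$. Let $W=\Lambda^{\rm even}U_{\mathbb C}$ be the half-spin module, where $U$ acts by wedging and $e_i^*$ by contraction $\iota_i$. Its weights have the form $\frac12\sum\pm a_i$.

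Take $\mathbf G=\mathrm{Spin}_{12}(\mathbb C)$. It is stable under conjugate transposition, which exchanges wedging and contraction. The differences of weights are $\pm2a_i$ and sums of an even number of distinct $\pm a_i$. The kernel on $W$ is central. So the assumptions of §2 hold.

Suppose $0<a_1<\dots<a_6<\frac12$ and $\sum a_i<1$. Define
$$B_0=\begin{pmatrix}A^{-T}&0\\0&A\end{pmatrix}\begin{pmatrix}1&\Omega\\0&1\end{pmatrix},\qquad C_0=\Lambda(A)\Big(1+\sum_{i<j}\Omega_{ij}\iota_i\iota_j\Big).$$
The last sum has square zero because $\Omega$ has rank 2. Hence $(B_0,C_0)\in\mathbf G$. Both matrices are integral and unitriangular in the order of their weights.

Give the $E$-system type $1$ and the $W$-system type $-1$, so that $G_E=B_0-B_0^T$ and $G_W=C_0+C_0^T$. Direct multiplication shows that $G_E$ is the pullback of $\Omega$ under
$$\partial(\xi,y)=A^{-1}\xi+y\pmod{U_4}.\tag{6}$$
This map is nonzero on each of the twelve basis vectors.

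**Lemma 3.** *These systems form a $\mathbf G$-pair, and $G_W$ is positive semidefinite.*

*Proof.* We must show that $(B_0+sG_E,\ C_0+sG_W)\in\mathbf G$ for all $s$. Congruence by $(\mathrm{diag}(g^{-T},g),\Lambda g)\in\mathbf G$ replaces $A$ by $g^TAg$ in all our formulas. So we may assume $A=\epsilon\oplus I_4$. The summand $I_4$ contributes an identity block to $B_0$ and an identity tensor factor to $C_0$.

On the remaining part of $E$,
$$\Theta:=B_0^{-1}G_E=\begin{pmatrix}-2&-2\epsilon\\-2\epsilon&2\end{pmatrix}=2h-u+u^T,\qquad h=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\quad u=\begin{pmatrix}0&2\epsilon\\0&0\end{pmatrix}.$$
Thus $\Theta\in\mathfrak{so}(E)$ and $\Theta^2=0$. Write $\sigma$ for the spin action of the Lie algebra.

On $\Lambda^1\mathbb R^2$ we have $C_0=\epsilon$, $G_W=0$ and $\sigma(\Theta)=0$. On $\Lambda^0\oplus\Lambda^2$, in the basis $1,\ e_2\wedge e_1$,
$$\sigma(h)=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\quad\sigma(u)=\begin{pmatrix}0&2\\0&0\end{pmatrix},\quad C_0=\begin{pmatrix}1&2\\0&1\end{pmatrix},\quad G_W=\begin{pmatrix}2&2\\2&2\end{pmatrix}.$$
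Hence $G_W\ge0$, $C_0^{-1}G_W=\sigma(\Theta)$ and $\sigma(\Theta)^2=0$. It follows that
$$(B_0+sG_E,\ C_0+sG_W)=(B_0,C_0)\cdot\big(e^{s\Theta},e^{s\sigma(\Theta)}\big)\in\mathbf G.\qquad∎$$

The reflections of the $W$-system preserve a positive definite lattice, so they generate a finite group.

### 5.2 The families

Take $\nu=(2,0,\dots,0)$, so that $a_1=2t$. Fix $r\in\{1,2,3,4\}$ and $\eta\in\{0,1\}$. Choose rationals
$$0<c_2=\dots=c_{r+1}<c_{r+2}<\dots<c_6\le\tfrac12,$$
with $c_2+\dots+c_5<\frac14$, and with $c_6=\frac12$ exactly when $\eta=1$. Perturb them so that $0<2t_0<c_2'<\dots<c_6'<\frac12$. Set
$$n=12-2r-\eta,$$
which takes every value from 3 to 10.

Put $\mu=e^{i\pi/3}$ and $q=-\mu^2$. For $e,f\in U$, define
$$[e,f]=(-Ae,\ e)+\mu\,(q^{-1}A^Tf,\ f)\in E .$$
Then
$$-Q[e,f]=\beta(e,e)+\beta(f,f)+\beta(f,e).\tag{7}$$
This real form is positive definite on $U_4\oplus U_4$ and has signature $(2,2)$ on $U_2\oplus U_2$. The vectors $[e,f]$ therefore form a real structure on $E$ of signature $(10,2)$. Inner products below use the polarization with $(v,v)=-2Q(v)$.

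Call a set of stationary $E$-points that merge as $c'\to c$ a *cluster*. Moving points pass entirely above or below each cluster. By (1), they do not change any combination of its thimbles that has zero boundary.

By (6), such combinations include $e_i-e_{i+1}$ and $e_i^*-e_{i+1}^*$ for $2\le i\le r$. When $\eta=1$ they also include $e_6+q^{-1}e_6^*$. Equivalently, $P_E(\Pi)$ fixes
$$[e_i-e_{i+1},0],\quad[0,e_i-e_{i+1}]\quad(2\le i\le r),\qquad\text{and }[0,e_6]\text{ if }\eta=1.$$
These vectors span a positive definite real space. Their orthogonal complement $E'\subset E$ has a real structure of signature $(n,2)$, and
$$P_E(\Pi)\subset SO(E').\tag{8}$$

### 5.3 Reflections

The involutions $a_1\mapsto-a_1$ and $a_1\mapsto1-a_1$ preserve the set of $E$-points modulo $\mathbb Z$. Let $\bar T$ be the resulting finite unramified quotient of $T$. Consider loops in $\bar T$ that move $a_1$ close to $0$ or $\frac12$, make a half-turn, and return along the mirror path.

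Suppose first that the approach stays in $0<\operatorname{Re}a_1<\frac12$, and that $a_1$ arrives with thimble $f\in U$. The six thimbles in this strip form a $\beta$-unitriangular basis of $U$. Their mirror thimbles form the dual basis, because transport is block diagonal and orthogonal. So the mirror of $f$ is $(Af,0)$ when $f$ is first, and $(A^Tf,0)$ when $f$ is last. By (6), these have boundaries $\partial f$ and $-\partial f$ respectively.

In both cases the half-turn preserves the local system. It exchanges $(0,f)$ with $(Af,0)$ or with $-q^{-1}(A^Tf,0)$, and fixes the other basis vectors. Thus the loop acts as the orthogonal reflection in
$$[f,0]\quad\text{(at }0),\qquad[0,f]\quad\text{(at }\tfrac12).$$

Let $J=\{1\}\cup\{r+1,\dots,5\}$. For $j\in J$, put
$$f_j=e_1-e_2-\dots-e_j,\qquad h_j=f_j-\beta(f_j,e_6)e_6 ,$$
so that $f_1=e_1$. Write $s_v$ for the reflection in $v$. Passing above a point does not change the moving thimble. We obtain reflections in the following roots.

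**(a)** Pass below $a_2,\dots,a_j$, and return above them to $0$. The root is $[f_j,0]$.

**(b)** Pass below $a_2,\dots,a_j$, above $a_{j+1},\dots,a_5$, and below $a_6$. Make a half-turn below $\frac12$, and return above everything to $0$, reading the return path in the quotient. The root is $s_{[0,h_j]}[h_j,0]=[h_j,-h_j]$.

**(c)** Pass above everything, including $\frac12$. Return below $a_6$ and above the other points to $0$. By (1), the root is
$$s_{[0,e_1]}[2e_6-3e_1,0]=[2e_6-3e_1,-e_1].$$

**(d)** Only when $\eta=0$, approach $\frac12$ above everything. The root is $[0,e_1]$.

None of these paths separates a cluster. In particular, (b) passes below all of $a_6,\frac12,1-a_6$, and (c) passes above all three. So they define loops in $\bar T$.

The roots lie in $E'$, and there are $2|J|+2-\eta=n+2$ of them. Those in (a) and (b) are independent. The functional $[e,f]\mapsto\beta(f,e_6)$ vanishes on them but not on (c). Only (d) fails to be orthogonal to $[0,e_6]$. So the roots form a basis of $E'$.

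Their non-orthogonality graph is connected. By (4), the roots (a) with consecutive indices have product 1, and $[f_1,0]$ and $[f_5,0]$ have product $-2$. The roots (b) have the same Gram matrix as the roots (a), since $h_j$ is the reflection of $f_j$ in $e_6$ for the form (4). The products of $[e_1,0]$ with $[h_1,-h_1]$, (c) and (d) are $-3$, $-3$ and $1$.

The group generated by these reflections is therefore irreducible on $E'$. It is infinite, because two independent roots have product $-2$. We now use a variant of Deligne's lemma on vanishing cycles (*Weil II*, §4.4).

**Lemma 4.** *An infinite irreducible subgroup of $O(E')$ generated by reflections has Zariski closure containing $SO(E')$.*

*Proof.* The closure is reductive, so the trace form is nondegenerate on its Lie algebra $0\ne\mathfrak h\subset\Lambda^2E'$. Choose a root $v$ with $\mathfrak hv\ne0$. The $(-1)$-eigenspace of $s_v$ on $\mathfrak h$ is $v\wedge\mathfrak hv$, so $\mathfrak hv\subset v^\perp$ is nondegenerate. The space $L=\mathbb Cv\oplus\mathfrak hv$ is nondegenerate and $\mathfrak h$-stable. Taking brackets gives $\mathfrak{so}(L)\subset\mathfrak h$.

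For any reflection $s$ in the group, $sL$ is $\mathfrak{so}(L)$-stable, so $sL=(sL\cap L)\oplus(sL\cap L^\perp)$. The first summand is nonzero, nondegenerate and $\mathfrak{so}(L)$-stable, hence equals $L$. Thus $L$ is invariant, and $L=E'$. ∎

Our loops return the vectors of the $E$-system up to sign. A finite-index subgroup of the group they generate therefore fixes those vectors and lies in $\Pi$, where it acts by $P_E$. By Lemma 4, the Lie algebra of the real Zariski closure of $P_E(\Pi)$ contains $\mathfrak{so}(n,2)$. By (8), it is either $\mathfrak{so}(n,2)$ or $\mathfrak{so}(n+2,\mathbb C)$.

Continuing (2) rationally to $|q|=1$ shows that $P_E(\Pi)$ preserves the nondegenerate sesquilinear form $B_E(q)$. This excludes the complex algebra.

Finally, the restriction of $W$ to $\mathrm{Spin}(E')$ is a sum of spin or half-spin representations. Applying Proposition 2 to one summand proves Theorem A(2). ∎

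## 6. Proof of Theorem B

If $X$ has genus at least 2, normalize its relative period lattice to be $\mathbb Z^2$. This gives a cover $p_0:X\to\mathbb T$, branched only over $0$ and equivariant for $\mathcal A=\mathrm{Aff}(X)$ acting on $\mathbb T$ by derivatives. For the first assertion of the theorem, take instead $X=\mathbb T$, $p_0=\mathrm{id}$ and $\mathcal A=SL_2(\mathbb Z)$.

In both cases $\mathcal A$ is the group of all affine maps preserving $S=p_0^{-1}(0)$, and $D\mathcal A$ has finite index in $SL_2(\mathbb Z)$. Let $\Gamma\le\mathcal A$ have finite index. Put $p=3p_0$, rescaling $X$ accordingly.

### Step 1. Point-pushing

Identify $\Sigma$ with $\mathbb T/\pm$ minus the three nonzero 2-torsion points, based at the image of $0$. By the Birman exact sequence, $\pi_1(\Sigma)\cong\Gamma(2)/\pm$. Under this identification, peripheral loops are parabolic and the linear action of $SL_2(\mathbb Z)$ becomes conjugation.

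Let $R\subset\mathbb T$ be the twelve points of order 4. Multiplication by 2 induces an equivariant unramified cover $(\mathbb T\setminus R)/\pm\to\Sigma$ of degree 4. Its group $K$ is normal of index 24 in $PSL_2(\mathbb Z)$. It is generated by peripheral loops, because the cover is a punctured sphere. Since $p$ is unramified over $R$, the composite
$$\pi_1(X\setminus p^{-1}R)\to\pi_1(\mathbb T\setminus R)\to K\tag{9}$$
is onto.

### Step 2. A point with small stabilizer

Choose $x\in X$ with $p_0(x)$ of order 3. Its stabilizer $\Gamma_x$ has finite index in $\Gamma$. Choose a finite-index normal subgroup $\Delta_0$ of $PSL_2(\mathbb Z)$ contained in both $K$ and the projective image of $\Gamma_x$.

The finite group $PSL_2(\mathbb Z)/\Delta_0$ acts faithfully on the hyperbolic surface $\mathbb H/\Delta_0$, hence faithfully on its homology $\Delta_0^{\rm ab}$. Choose a vector with trivial stabilizer, and reduce it modulo a large prime $\ell$. With $\Delta=[\Delta_0,\Delta_0]\Delta_0^\ell$, we obtain $z\in\Delta_0/\Delta$ whose stabilizer under conjugation is exactly $\Delta_0$.

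Let $Z\to\mathbb T$ be the regular branched cover defined by $\pi_1(\mathbb T\setminus R)\to K/\Delta$. It is ramified over every point of $R$, since a peripheral loop lying in $\Delta_0$ has nonzero homology class modulo $\ell$. The group $SL_2(\mathbb Z)$ acts on $Z$ fixing the base point, and acts on the fibre $K/\Delta$ over $0$ by conjugation.

Put $X_1=X\times_{\mathbb T}Z$, using $p$. It is connected by (9), and $\mathcal A$ acts on it diagonally. The deck group of $X_1\to X$ is generated by inertia over $R$. So $X$ is the largest intermediate cover of $X_1\to\mathbb T$ unramified over $R$.

The stabilizer of $(x,z)$ in $\mathcal A$ lies in $\Gamma$. Indeed, after multiplication by an element of $\Gamma_x$, a stabilizing element fixes $x$ and has derivative $\pm I$. The sign is $+$ because $p_0(x)$ has order 3. A translation fixing a regular point is trivial.

Define disjoint finite $\Gamma$-invariant subsets of $X_1$, both lying over $0$:
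$$S_0=S\times\{1\},\qquad S_1=\Gamma\cdot(x,z).$$

### Step 3. Marking these sets without creating translations

Let $\hat X\to X_1$ be the mod 2 homology cover, with deck group $H$. Let $\hat S_j$ be the preimage of $S_j$. Choose distinct odd primes $\ell_0,\ell_1>d:=\deg(X_1\to\mathbb T)$.

Let $V_j$ be $H_1(\hat X\setminus\hat S_j,\mathbb F_{\ell_j})$ modulo its $H$-invariants. Then $V_j^H=0$ by Maschke's theorem. Each peripheral class is nonzero in $V_j$, because $H$ permutes the punctures freely and distinct punctures have distinct classes.

The group $V=V_0\oplus V_1$ defines a branched cover $\hat Y\to\hat X$, which is regular over $X_1$. Every element of $\Gamma$ lifts to $\hat Y$. By Schur–Zassenhaus, the deck group over $X_1$ is $V\rtimes H$, and all complements are conjugate. Since $V^H=0$, the complement $H$ is self-normalizing.

Set $Y=\hat Y/H$. Every element of $\Gamma$ lifts to $Y$, and the lift is unique. The cover $Y\to X_1$ has degree $|V|$. It has ramification index $\ell_j$ at every point over $S_j$, and is unramified elsewhere.

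### Step 4. There are no other affine maps

Let $g\in\mathrm{Aff}(Y)$. The branch locus of $Y\to\mathbb T$ is $R\cup\{0\}$, and all points over $R$ are singular. So the relative period lattice is $\frac14\mathbb Z^2$. Hence $Dg\in SL_2(\mathbb Z)$, and $g$ descends to an affine map of $\mathbb T$ preserving the branch locus.

The translation part $\tau$ of that map lies in the branch locus, so $4\tau=0$. The thirteen branch points sum to zero, so also $13\tau=0$. Thus $\tau=0$.

Next, $X_1$ is the only intermediate cover of degree $d$. Indeed, its compositum with another such cover has degree over $X_1$ that is at most $d$ and divides $|V|$, so that degree is 1. Therefore $g$ descends to $X_1$, and then to $X$ by Step 2.

The points over $S_j$ are exactly those whose ramification index over $\mathbb T$ is divisible by $\ell_j$. So $g$ preserves $S_0$ and $S_1$. In particular, it induces an element $a\in\mathcal A$ on $X$. On $X_1$, the map $a^{-1}g$ is a deck transformation over $X$ preserving $S_0$, and is therefore trivial. Finally $a(x,z)\in\Gamma(x,z)$, so $a\in\Gamma$ by Step 2. Hence $\mathrm{Aff}(Y)\cong\Gamma$. ∎

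## 7. Proof of Theorem C

Let $\psi:\Gamma\to\Phi$ be a finite quotient through which $\rho$ factors. Choose $m\geq 2$ such that $\rho$ embeds in $\mathbb R[\Phi]^m$.

For a large prime $\ell$, the compact modular curve $X_0(\ell)$ has large genus. Choose a surjection $\pi_1(X_0(\ell))\to\Phi$ that is trivial on $m$ handles. Let $C\to X_0(\ell)$ be the corresponding cover. Choose a nonseparating curve in each of those handles. Their lifts are disjoint and have dual curves, so they span an isotropic copy of $\mathbb R[\Phi]^m$ in $H_1(C,\mathbb R)\cong H^1(C,\mathbb R)$.

Let $\varphi:\Gamma_0(\ell)/\pm\to\Phi$ be the induced homomorphism. It kills parabolics. The parabolics $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\ell&1\end{smallmatrix}\right)$ generate $PSL_2(\mathbb Z)/K$, because $\ell\nmid24$. Hence
$$\ker\varphi\cdot K=PSL_2(\mathbb Z).\tag{10}$$

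Put $X^\circ=X\setminus p^{-1}R$ and $\pi=\pi_1(X^\circ)$. Let $\tilde\Gamma$ be the group of all lifts of elements of $\Gamma$ to the universal cover of $X^\circ$. The equivariant map $X^\circ\to\Sigma$ gives a homomorphism
$$\theta:\tilde\Gamma\to\pi_1(\Sigma)\rtimes PSL_2(\mathbb Z)\to PSL_2(\mathbb Z).$$
The second arrow is multiplication, which is a homomorphism because the action is conjugation. By (9), $\theta(\pi)=K$. Define
$$\tilde\Gamma'=\{g\in\tilde\Gamma:\ \theta(g)\in\Gamma_0(\ell)/\pm,\ \ \varphi(\theta(g))=\psi(g)\}.$$
This subgroup has finite index, and it surjects onto $\Gamma$ by (10). So $\Gamma$ acts affinely on the origami $X'\to X$ defined by $\tilde\Gamma'\cap\pi$.

The map $\theta$ takes peripheral loops to parabolics. It therefore induces a homomorphism $\pi_1(X')\to\pi_1(C)$ with finite-index image. Pullback $H^1(C,\mathbb R)\to H^1(X',\mathbb R)$ is injective and respects cup products. It is $\Gamma$-equivariant, with $\Gamma$ acting on $H^1(C,\mathbb R)$ through $\psi$.

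Thus $H_1(X',\mathbb R)$ contains an isotropic copy of $\rho$. Apply Theorem B to $(X',\Gamma)$ and transfer this subspace to the resulting origami $Y$. ∎
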